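\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\Ss}{\mathsf S}
\newcommand{\N}{\mathsf N}
\newcommand{\Gl}{\mathsf{GL}}
\newcommand{\Or}{\mathsf O}
\newcommand{\sg}{\mathfrak s}
\newcommand{\pca}{\mathcal P}
\newcommand{\sca}{\mathcal S}
\newcommand{\cca}{\mathcal C}
\newcommand{\eca}{\mathcal E}
\newcommand{\uca}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
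\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Einstein fillings of nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every left-invariant metric on a compact nilmanifold is the conformal infinity of a Poincar\'e--Einstein metric on a disc bundle. We also classify the complete Einstein manifolds of negative scalar curvature on which a simply-connected nilpotent, or unimodular completely solvable, Lie group acts properly with cohomogeneity one. Each of them is determined by its structure at infinity, and its cusp converges to an Einstein solvmanifold depending only on the group.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Poincar\'e--Einstein metric} on the interior of a compact manifold with boundary $Y^n$, $n\geq 2$, is a metric $g$ with $\ric_g=-g$ such that $\tau^2g$ extends to a $C^2$ metric up to the boundary, where $\tau$ is a defining function for $Y$. The conformal class induced on $Y$ is the \emph{conformal infinity} of $g$. The filling problem, which goes back to \cite{FG85}, asks which conformal classes arise in this way. It can be solved near the round sphere and near other non-degenerate examples \cite{GL91}, \cite{Biq00}, \cite{Lee06}, and there are obstructions once the filling manifold is fixed \cite{GH17}. Away from known solutions it is largely open, even for locally homogeneous data. A notable exception is the case of left-invariant metrics on $S^3$, treated by Hitchin with twistor methods \cite{Hit95}.

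Let $Y=\Gamma\backslash\N$ be a compact nilmanifold. The torus $Z(\N)/(\Gamma\cap Z(\N))$ has positive dimension and acts freely on $Y$, and we call its circle subgroups \emph{central circles}. Our first result solves the filling problem for all left-invariant metrics on these spaces:

\begin{teointro}\label{thm_A}
Let $Y^n$, $n\geq2$, be a compact nilmanifold with a left-invariant metric $k$. Then, for every central circle $S^1$, the manifold $Y\times_{S^1}\RR^2$ carries a Poincar\'e--Einstein metric with conformal infinity $[k]$.
\end{teointro}

Unless $Y$ is a torus, these conformal classes have negative Yamabe constant. If $\dim Z(\N)\geq 2$, each of them has infinitely many fillings, distinguished by the subgroup of $\Gamma$ which they kill. Explicit fillings were known for flat tori \cite{HM98}, \cite{And03}, and for circle bundles over tori within the ansatz of \cite{PP87} and its variants. To our knowledge, no earlier result covers arbitrary nilpotent groups.

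We can say more when no circle is collapsed. \emph{From now on, $\Ss$ is a simply-connected, unimodular, completely solvable Lie group of dimension $n\geq2$}, with Lie algebra $\sg$. Completely solvable means that all adjoint maps have real eigenvalues, so nilpotent groups are included.

Let $(\sg_a)_{a\in\RR}$ be an increasing, right-continuous filtration of $\sg$ by subspaces, running from $0$ to $\sg$, with $[\sg_a,\sg_b]\subset\sg_{a+b}$. The graded Lie algebra $\gr\sg=\bigoplus_a\sg_a/\sg_{<a}$ has a derivation $D$, acting by $a$ on the summand of degree $a$. A \emph{soliton infinity} consists of such a filtration and of an inner product $k$ on $\gr\sg$, making the summands orthogonal, whose Ricci endomorphism satisfies
\begin{equation}\label{eq_sol}
\Ric+\Id=(\tr D)\,D,\qquad \tr D>0 .
\end{equation}
In other words, $(\gr\sg,k)$ is a solvsoliton \cite{Lau11}, graded by its soliton derivation. A curve $h(r)$ of inner products on $\sg$ is \emph{asymptotic} to this infinity if $h(r)(e^{-rD}\cdot,e^{-rD}\cdot)\to k$ as $r\to+\infty$. Here $\gr\sg$ is identified with $\sg$ by a splitting of the filtration, whose choice is irrelevant by Lemma \ref{lem_geod}.

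\begin{teointro}\label{thm_B}
Any connected, complete manifold $(M^{n+1},g)$ with $\ric_g=-g$ and a proper isometric action of $\Ss$ is of the form
\[
M=\RR\times\Ss,\qquad g=dr^2+h(r),
\]
for a curve $h$ of left-invariant metrics with increasing volume. Each such curve is asymptotic to exactly one soliton infinity. Conversely, every soliton infinity arises from exactly one such curve.
\end{teointro}

Thus, as in the homogeneous case \cite{Heb98}, \cite{Lau10}, the classification reduces to the algebraic equation \eqref{eq_sol}. Cort\'es and Saha \cite{CS22} obtained the classification for the three-dimensional Heisenberg group, assuming an additional circle symmetry: see Remark \ref{rem_heis}. Left-invariant contact structures with a compatible almost complex structure give soliton infinities for which $\gr\sg$ is a Heisenberg algebra. Boundary data of this filtered kind were introduced in \cite{Biq00}, \cite{BM06}.

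If the filtration has a single jump, at $a=1/\sqrt n$, then $\gr\sg$ is abelian and every inner product satisfies \eqref{eq_sol}. This gives

\begin{corintro}\label{cor_C}
Every left-invariant conformal class on $\Ss$ is the conformal infinity, at $r=+\infty$, of a complete $\Ss$-invariant metric $g=dr^2+h(r)$ on $\RR\times\Ss$ with $\ric_g=-g$. This metric is unique up to translation in $r$.
\end{corintro}

When the conformal class contains a non-flat solvsoliton, this is the Einstein metric found by Thompson \cite{Tho24}, whose orbits are pairwise homothetic. Other Einstein metrics built from nilsolitons appear in \cite{Her08}. In Corollary \ref{cor_C} the group need not admit any soliton. This is in contrast to the case of a compact orbit space, where the orbits of the nilradical are nilsolitons \cite{BL23} and the manifold splits off a homogeneous factor \cite{MW26}.

The other end of $M$ forgets the data at infinity:

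\begin{teointro}\label{thm_D}
All metrics in Theorem \ref{thm_B} have bounded curvature. As $r\to-\infty$ they converge in pointed Cheeger--Gromov topology to an Einstein solvmanifold, which depends only on $\Ss$.
\end{teointro}

For non-abelian $\Ss$, the limit is the one-dimensional Einstein extension of the solvsoliton which, by B\"ohm and Lafuente \cite{BL19}, attracts all homogeneous Ricci flows on $\Ss$. As an application we obtain

\begin{corintro}\label{cor_E}
For every compact infranilmanifold $Y^n$, $n\geq2$, there is a complete Einstein metric of bounded curvature on $\RR\times Y$ with one end of finite volume and one conformally compact end.
\end{corintro}

Our uniqueness statements concern invariant metrics only, and we make no uniqueness claim in Theorem \ref{thm_A}.

The proofs transfer the main idea of \cite{BL19} from the Ricci flow to a second order equation. That idea is to control a curve of left-invariant metrics by the stratum $\sca_\beta$ containing the Lie bracket, using the $\beta$-volume to keep limits inside the stratum, where there is only one soliton. We recall these tools in Section \ref{sec_strat}. In Section \ref{sec_eq} they give a sharp bound for the scalar curvature of the orbits, which prevents the Hamiltonian constraint from degenerating. In Section \ref{sec_A} we combine this bound with a degree argument to prove Theorem \ref{thm_A}; see \cite{And08}, \cite{But18} for earlier uses of degree theory in this context. Theorem \ref{thm_D} is proved in Section \ref{sec_cusp}, and the soliton infinity is constructed in Section \ref{sec_end}. Section \ref{sec_B} contains the proof of Theorem \ref{thm_B}. Its main point is that, under the scalar curvature bound, the square root action of \cite{BSW62} is concave when volume is used as the parameter. The outcome resembles Kronheimer's description of solutions to Nahm's equations by their limits \cite{Kro90}.

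\section{Left-invariant metrics and the stratification}\label{sec_strat}

In this section we collect the properties of left-invariant metrics on $\Ss$ which are needed later. Throughout, $c$ and $C$ denote positive constants which may change from line to line.

Let $\pca$ be the space of inner products on $\sg$. We identify a tangent vector $2h(A\cdot,\cdot)$ at $h$ with the $h$-self-adjoint map $A$, and set $|A|^2=\tr A^2$. Then $\pca$ is a simply-connected symmetric space of non-positive curvature, with geodesics $h(e^{rA}\cdot,e^{rA}\cdot)$. Along a curve with velocity $L$ the covariant derivative is $\nabla_rA=A'+[L,A]$, so that $\nabla_rL=L'$. We fix a background inner product and put
\[
v(h)=\sqrt{\det h},\qquad x=\log v,\qquad s(h)=-\scal(h).
\]
The gradient $\nabla x=\Id$ is parallel. Since $\Ss$ is unimodular we have $\nabla s=2\Ric$. As $s$ is invariant under automorphisms, $\tr(\Ric E)=0$ for every derivation $E$.

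Let $\mu$ be the bracket of $\sg$, let $\{e_i\}$ be an $h$-orthonormal basis, and let $A$ be diagonal in this basis with entries $a_i$. By \cite[7.39]{Bes87},
\[
s\big(h(e^A\cdot,e^A\cdot)\big)=\tfrac14\sum_{i,j,l}(\mu_{ij}^l)^2e^{2(a_l-a_i-a_j)}+\tfrac12\sum_i\tr\big((\ad e_i)^2\big)e^{-2a_i}.
\]
We write this as $\sum_\alpha c_\alpha e^{2\alpha(A)}$, where $\alpha$ runs through a fixed finite set of linear forms of norm at most $\sqrt3$. Complete solvability gives $c_\alpha\geq0$. Hence
\begin{equation}\label{eq_weights}
\la\Ric,A\ra=\sum_\alpha c_\alpha\,\alpha(A),\qquad \Hess s(A,A)=4\sum_\alpha c_\alpha\,\alpha(A)^2 .
\end{equation}
It follows that $s$ is non-negative and convex, that $\Hess s(A,A)=0$ only if $A$ is a derivation, and that
\begin{equation}\label{eq_bounds}
|\mu|_h^2\leq4s,\qquad |\Ric|\leq\sqrt3\,s .
\end{equation}

A geodesic $\gamma(r)=k(e^{rD}\cdot,e^{rD}\cdot)$ defines a filtration of the vector space $\sg$, with $\sg_a$ the sum of the eigenspaces of $D$ for the eigenvalues $\leq a$. We write $[\gamma]$ for the inner product induced by $k$ on the graded vector space.

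\begin{lemma}\label{lem_geod}
Two geodesics $\gamma_0,\gamma_1$ stay at bounded distance as $r\to+\infty$ if and only if they define the same filtration. In that case, for $r\geq r_0$,
\[
\big|\dist(\gamma_0(r),\gamma_1(r))-\dist([\gamma_0],[\gamma_1])\big|\leq Ce^{-c(r-r_0)},
\]
where $c,C$ depend only on the spectrum of $D$ and on a bound for $\dist(\gamma_0(r_0),\gamma_1(r_0))$.
\end{lemma}

\begin{proof}
The condition is necessary, since $\sg_a=\{X:|X|_{\gamma(r)}=O(e^{ar})\}$. Suppose that it holds. We may assume $r_0=0$. We have $D_1=u^{-1}D_0u$, where $u-\Id$ strictly lowers the filtration and $u$ is bounded in terms of the initial distance. The isometry of $\pca$ given by pull-back by $e^{-rD_0}$ maps $\gamma_0(r)$ to $[\gamma_0]$, and $\gamma_1(r)$ to the pull-back of $[\gamma_1]$ by $e^{rD_0}ue^{-rD_0}$. The latter map converges exponentially to $\Id$.
\end{proof}

The group $\Gl(\sg)$ acts on $\Lambda^2\sg^*\otimes\sg$ by change of basis, with infinitesimal action $\pi$. The metric Lie algebra $(\mu,\la q\cdot,q\cdot\ra)$ is isomorphic to $(q\cdot\mu,\la\cdot,\cdot\ra)$. All brackets in $\overline{\Gl(\sg)\cdot\mu}$ are unimodular and completely solvable. The filtration of $\gamma$ satisfies $[\sg_a,\sg_b]\subset\sg_{a+b}$ if and only if $e^{rD}\cdot\mu$ is bounded for $r\geq0$, and then $e^{rD}\cdot\mu$ converges exponentially to the bracket $\mu_{\gr}$ of $\gr\sg$. So a soliton infinity is represented by a geodesic $\gamma$, and $h$ is asymptotic to it precisely when $\dist(h(r),\gamma(r))\to0$.

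The non-zero brackets are partitioned into finitely many $\Gl(\sg)$-invariant strata $\sca_\beta$, labelled by symmetric maps $\beta$ of trace $-1$. A non-zero bracket in $\overline{\sca_\beta}\setminus\sca_\beta$ lies in a stratum $\sca_{\beta'}$ with $|\beta'|>|\beta|$: see \cite[Thm.~3.1]{BL19}. Suppose that $\mu\in\sca_\beta$, and that it is gauged correctly in the sense of \cite[\S3]{BL19}. Every $h\in\pca$ can be written as $\la q\cdot,q\cdot\ra$ with $q$ in the parabolic subgroup $\mathsf Q_\beta=\RR_{>0}\times\mathsf{SL}_\beta$. Then $\beta_h=q^{-1}\beta q$ defines a smooth vector field on $\pca$. The $\RR_{>0}$-component of $q$ is the \emph{$\beta$-volume} $v_\beta(h)$, and $\nabla\log v_\beta=-\beta_h$. In the unimodular case, the results of \cite[Thm.~4.2, Prop.~4.4, \S5]{BL19}, which build on \cite{Lau10} and \cite{BL18}, read as follows.

\begin{theorem}[\cite{BL19}]\label{thm_BL}
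Let $\mu\in\sca_\beta$ be as above.
\begin{itemize}
\item[(i)] On $\pca$ we have $\la\Ric,\beta_h\ra\geq|\beta|^2s$ and $v_\beta(h)\geq c\,|\mu|_h^{-1}$.
\item[(ii)] For a solvsoliton in $\overline{\Gl(\sg)\cdot\mu}\cap\sca_{\beta'}$, the map $\Ric/s$ is conjugate to $\beta'$. Moreover, $\beta'+|\beta'|^2\Id$ is positive semi-definite, and its rank is the dimension of the nilradical.
\item[(iii)] The set $\overline{\Gl(\sg)\cdot\mu}\cap\sca_\beta$ contains a solvsoliton, which is unique up to scaling and the action of $\Or(\sg)$.
\end{itemize}
\end{theorem}

We set
\[
s_0=|\beta|^{-2},\qquad \sigma=n-s_0,\qquad B=\Id+s_0\,\beta_h .
\]
If $\sg$ is abelian, we set instead $s_0=0$, $\sigma=n$ and $B=\Id$.

\begin{corollary}\label{cor_strat}
We have $\la\Ric,B\ra\geq0$, $s_0|\Ric|^2\geq s^2$ and $\tr B=|B|^2=\sigma>1$. In particular $s_0<n-1$.

If $\nu\in\overline{\Gl(\sg)\cdot\mu}$ satisfies \eqref{eq_sol} for a derivation $D$ of $\nu$, then $|D|=1$, the spectrum of $D$ belongs to a finite list, and $s(\nu)=n-(\tr D)^2\leq s_0$. For $\mu\neq0$, equality implies $\nu\in\sca_\beta$.
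\end{corollary}

\begin{proof}
We may assume $\mu\neq0$. The first two inequalities follow from (i) and Cauchy--Schwarz, and $\tr B=|B|^2=\sigma$ follows from $\tr\beta=-1$. The soliton in (iii) is unimodular and non-abelian, so its nilradical has dimension at least two. By (ii), $B\geq0$ has rank at least two. Thus $\sigma^2=(\tr B)^2>|B|^2=\sigma$.

Pairing \eqref{eq_sol} with $D$, $\Id$ and $\Ric$ gives $|D|=1$, $n-s=(\tr D)^2$ and $|\Ric|^2=s$. If $\nu=0$, then $D=\Id/\sqrt n$. If $\nu\in\sca_{\beta'}$, then $s(\nu)=|\beta'|^{-2}$ by (ii). The remaining claims now follow from (ii) and the properties of the strata.
\end{proof}

\section{The Einstein equation}\label{sec_eq}

In this section we derive the basic estimates. Let $h(r)$ be a curve in $\pca$ with velocity $L$, and put $\theta=\tr L=x'$. These are the shape operator and the mean curvature of the orbits for $g=dr^2+h(r)$. By the Gauss, Codazzi and Riccati equations (see \cite{EW00}), $\ric_g=-g$ is equivalent to
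\begin{align}
L'+\theta L&=\Ric+\Id,\label{E1}\\
\theta^2-|L|^2&=n-1-s,\label{E2}\\
\tr(L\ad X)&=0\qquad\text{for all }X\in\sg.\label{E3}
\end{align}
Set $\cca=\theta^2-|L|^2-(n-1-s)$. Equation \eqref{E1} says that $(vL)'=v(\Ric+\Id)$, and it implies $\cca'=-2\theta\,\cca$. Therefore, along \eqref{E1},
\begin{equation}\label{eq_cons}
v^2\,\cca\quad\text{and}\quad v\tr(L\ad X)\quad\text{are constant.}
\end{equation}
By a \emph{solution} we mean a curve satisfying \eqref{E1} and \eqref{E2}. A solution is \emph{complete} if it is defined on $\RR$ and also satisfies \eqref{E3}.

It is sometimes convenient to move the bracket. Write $h=\la q\cdot,q\cdot\ra$ with $q'=qL$, and set $\nu=q\cdot\mu$, $\ell=qLq^{-1}$. Then $\ell$ is symmetric, and \eqref{E1} becomes the polynomial system
\begin{equation}\label{eq_bracket}
\nu'=\pi(\ell)\nu,\qquad \ell'=\Ric_\nu+\Id-(\tr\ell)\,\ell .
\end{equation}

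\begin{lemma}\label{lem_evol}
Let $\ep=1-|L|^2$ and $\eca=2|L'|^2+\Hess s(L,L)\geq0$. Along any solution,
\begin{align}
\theta'&=n-s-\theta^2=\ep,\label{eq_theta}\\
s''+\theta s'&\geq2s\,(s/s_0-1)\qquad\text{if }\mu\neq0,\label{eq_s}\\
\ep''+\theta\ep'&=2\ep(1-\ep)-\eca.\label{eq_eps}
\end{align}
\end{lemma}

\begin{proof}
The trace of \eqref{E1} and \eqref{E2} give \eqref{eq_theta}. Next, $s'=2\la\Ric,L\ra$ and
\[
s''=\Hess s(L,L)+2\la\Ric,L'\ra\geq2|\Ric|^2-2s-\theta s',
\]
so \eqref{eq_s} follows from Corollary \ref{cor_strat}. Finally, differentiating \eqref{E1} covariantly and pairing with $L$ yields
\[
\la\nabla_rL',L\ra+\theta\la L',L\ra+\ep|L|^2=\tfrac12\Hess s(L,L),
\]
which is \eqref{eq_eps}.
\end{proof}

\begin{proposition}\label{prop_apriori}
A complete solution satisfies $s\leq s_0$, $|L|\leq1$ and $0<\sigma-1\leq\theta^2\leq n$. In particular, $\theta$ is non-decreasing and has no zeros.
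\end{proposition}

\begin{proof}
On a complete manifold with Ricci curvature bounded below, a smooth function $f\geq0$ with $\Delta f\geq2f(f/a-1)$, $a>0$, satisfies $f\leq a$ \cite{CY75}. On $(\RR\times\Ss,g)$ the Laplacian of a function of $r$ is $f''+\theta f'$. By \eqref{eq_s} and \eqref{eq_eps} this applies to $f=s$ and to $f=|L|^2$. The claims on $\theta$ follow from \eqref{E2} and \eqref{eq_theta}.
\end{proof}

From now on, complete solutions are oriented so that $\theta>0$.

A solution on a half-line is called \emph{asymptotically hyperbolic} if $s\to0$ and $|L-\Id/\sqrt n|\to0$ as $r\to+\infty$. We denote by $L^\circ$ the trace-free part of $L$.

\begin{lemma}\label{lem_AH}
Let $\tau=e^{-r/\sqrt n}$. For an asymptotically hyperbolic solution, $\tau^2g=n\,d\tau^2+\tau^2h$ extends to a $C^2$ metric up to $\tau=0$. Among solutions, being asymptotically hyperbolic is an open condition on the initial values and the bracket, and $\lim\tau^2h$ depends continuously on them.
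\end{lemma}

\begin{proof}
By \eqref{E2},
\begin{equation}\label{eq_constr}
\theta^2=n+\tfrac n{n-1}\big(|L^\circ|^2-s\big).
\end{equation}
Eliminating $\tr\ell$ from \eqref{eq_bracket} in this way, we get a system for $(\nu,\ell^\circ)$ which has a sink at the origin, with eigenvalues $-1/\sqrt n$ and $-\sqrt n$. Its basin is open, and there $K=L-\Id/\sqrt n$ decays exponentially, locally uniformly in the data. As $K$ is the velocity of $p=\tau^2h$, the limit of $p$ exists in $\pca$ and is continuous in the data.

Consequently $\tau^{-2}\Ric_h=\Ric_p$ and $\tau^nv$ converge. From $(vL^\circ)'=v\Ric^\circ$ we see that $\tau^{-2}L^\circ$ converges, by l'H\^opital's rule if $n\geq3$, and because $\Ric=0$ if $n=2$. By \eqref{eq_constr}, $\tau^{-2}K$ converges. So does $\tau^{-2}K'$, since $K'=\Ric-\theta K-(\tr K)\Id/\sqrt n$. As $p'=2pK$, both $\partial_\tau p$ and $\partial_\tau^2p$ have limits at $\tau=0$.
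\end{proof}

\section{Proof of Theorem \ref{thm_A}}\label{sec_A}

In this section we shoot from a singular orbit and show that every conformal class is reached. Fix a central element $0\neq Z\in\sg$, and let $\bar\sg=\sg/\RR Z$. Each $h\in\pca$ can be written uniquely as
\[
h=\bar h+\phi^2\,\omega\otimes\omega,\qquad \phi=|Z|_h,\quad \omega\in\sg^*,\quad\omega(Z)=1,
\]
where $\bar h$ is an inner product on $\bar\sg$. We normalize determinants so that $v=\phi\sqrt{\det\bar h}$. The hypersurfaces $\pca_Z=\{\phi=1\}$ and $\pca_1=\{v=1\}$ are both diffeomorphic to Euclidean space.

The following singular initial value problem is of the type studied in \cite{EW00}.

\begin{lemma}\label{lem_bolt}
For each $h_*=\bar h_*+\omega_*\otimes\omega_*\in\pca_Z$ there is a solution, defined for small $r>0$, such that $\bar h$, $\omega$ and $\phi/r$ are even analytic functions with values $\bar h_*$, $\omega_*$ and $1$ at $r=0$. It satisfies \eqref{E3}, and it depends continuously on $h_*$ and on the bracket.
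\end{lemma}

\begin{proof}
Let $\bar L=\frac12\bar h^{-1}\bar h'$ and $\eta=\bar h^{-1}\omega'\in\bar\sg$. With respect to the moving decomposition $\sg=\ker\omega\oplus\RR Z\simeq\bar\sg\oplus\RR$ we have
\[
L=\begin{bmatrix}\bar L&\frac12\phi^2\eta\\[2pt] \frac12\omega'&\phi'/\phi\end{bmatrix},\qquad
\Ric=\begin{bmatrix}\Ric_{\bar h}+\phi^2R_1&\phi^2R_2\\ \star&\phi^2R_3\end{bmatrix}.
\]
By O'Neill's formulas \cite[9.36]{Bes87}, the $R_i$ are analytic functions of $(\mu,\bar h,\omega)$, and $R_3\geq0$. Both sides of \eqref{E1} are self-adjoint, so that equation is equivalent to
\begin{align}
(v\bar L)'&=v\big(\Id+\Ric_{\bar h}+\phi^2R_1-\tfrac12\phi^2\,\omega'\otimes\eta\big),\nonumber\\
(v\phi^2\eta)'&=2v\phi^2R_2,\label{eq_eta}\\
(v\phi'/\phi)'&=v\big(1+\phi^2R_3+\tfrac12\phi^2|\eta|^2\big).\label{eq_phi}
\end{align}
We replace \eqref{eq_phi} by the trace equation $v''=(n-s)v$, and write $v=re^\psi$. For $y=(y_1,y_2,y_3)=(\bar h,\psi,\omega)$ the system takes the form
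\[
y_j''+\tfrac jr\,y_j'=F_j(r^2,y,y'),\qquad j=1,2,3,
\]
with $F_j$ analytic and even in $y'$. Prescribe $y(0)=(\bar h_*,\log v_*,\omega_*)$, where $v_*=v(h_*)$. The integral equations
\[
y_j'(r)=r\int_0^1t^jF_j\big(t^2r^2,y(tr),y'(tr)\big)\,dt
\]
define a contraction on a ball of bounded odd holomorphic functions $y'$ on a small disc. This gives existence and continuous dependence. As $r\to0$ we have $vL\to v_*\,\omega_*\otimes Z$. Since $Z$ is central, both constants in \eqref{eq_cons} vanish.
\end{proof}

Let $\uca\subset[0,1]\times\pca_Z$ be the set of pairs $(t,h_*)$ for which this solution, computed for the bracket $t\mu$, exists for all $r>0$ and is asymptotically hyperbolic. Put $u=v^{-2/n}h$ and
\[
\Psi:\uca\to\pca_1,\qquad \Psi(t,h_*)=\lim_{r\to\infty}u(r).
\]
By Lemma \ref{lem_AH}, $\uca$ is open and $\Psi$ is continuous.

\begin{proposition}\label{prop_proper}
For every $k\in\pca_1$ the set $\Psi^{-1}(k)$ is compact.
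\end{proposition}

\begin{proof}
Let $(t,h_*)\in\Psi^{-1}(k)$. All constants below depend only on $\mu$, $Z$ and $k$.

\emph{Step 1: the scalar curvature.} We claim that $s\leq s_0$. This is clear if $t\mu=0$, and otherwise $t\mu$ lies in the same stratum as $\mu$. The function $s$ is smooth and even at $r=0$ and tends to $0$ at infinity, so it attains its maximum. There $s''+\theta s'\leq0$; at $r=0$ this expression is to be read as its limit $2s''(0)$. The claim follows from \eqref{eq_s}.

Now $v''=(n-s)v$ with $1<n-s\leq n$, $v(0)=0$ and $v'(0)=v_*$. By Sturm comparison and \eqref{E2},
\[
1\leq\theta\leq\sqrt n\coth(\sqrt n\,r),\qquad |L|\leq\theta,
\]
and $v=v_*r\,(1+O(r^2))$, $v\geq v_*r$ on $(0,1]$. Moreover, \eqref{eq_phi} gives
\begin{equation}\label{eq_phi2}
v\,\phi'/\phi\geq v_*+\int_0^rv\geq v'/n .
\end{equation}

\emph{Step 2: the interval $(0,1]$.} By \eqref{eq_bounds} we have $|\nabla_r(vL)|\leq Cv$, hence $v|L|\leq v_*(1+Cr^2)$. Comparing this with \eqref{eq_phi2} and using $|L|^2\geq(\phi'/\phi)^2+|\bar L|^2$, we find $\phi'/\phi=1/r+O(r)$ and $|\bar L|\leq C$. So $\phi$ is comparable to $r$, and $\bar h$ to $\bar h_*$. Since $\phi^2R_2$ is a component of $\Ric Z$, its norm is at most $Cr$. Integrating \eqref{eq_eta} then gives $|\eta|\leq C$. Altogether,
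\begin{equation}\label{eq_near}
\dist(h(1),h_*)\leq C .
\end{equation}
By \eqref{eq_phi2}, the function $|Z|_u=\phi\,v^{-1/n}$ is non-decreasing on $(0,\infty)$, with limit $|Z|_k$. Hence $v(1)\geq c$, and $v(r)\geq ce^r$ for $r\geq1$.

\emph{Step 3: the interval $[1,\infty)$.} Here the speed $|L^\circ|$ of $u$ is at most $C_0=\sqrt n\coth\sqrt n$. By \eqref{E1} and \eqref{eq_bounds},
\begin{equation}\label{eq_damp}
|L^\circ|'\leq-|L^\circ|+\sqrt3\,s
\end{equation}
almost everywhere. Let $r_1\geq1$ be minimal such that $\dist(u(r),k)\leq C_0+1$ for all $r\geq r_1$. For these $r$ we have
\begin{equation}\label{eq_sdecay}
s(h)=v^{-2/n}s(u)\leq Ce^{-2r/n}.
\end{equation}
If $r_1>1$, integrating \eqref{eq_damp} gives
\[
C_0+1\leq\int_{r_1}^\infty|L^\circ|\leq C_0+Ce^{-2r_1/n}.
\]
Thus $r_1\leq C$ in all cases, and $\dist(u(1),k)\leq C$. Since $\phi(1)=v(1)^{1/n}|Z|_{u(1)}$ is bounded, also $v(1)\leq C$. Hence $h(1)$ lies in a fixed compact set, and by \eqref{eq_near} so does $h_*$.

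Finally, consider a limit of points in $\Psi^{-1}(k)$. The corresponding solution inherits the bounds of Step 1, so it exists for all $r>0$. It also inherits \eqref{eq_sdecay} for $r\geq C$. By \eqref{eq_damp} and \eqref{eq_constr} it is asymptotically hyperbolic. The limit point therefore lies in $\uca$, and by continuity in $\Psi^{-1}(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Take $\Ss=\N$, and let $Z$ generate the given central circle with period $2\pi$. For $t=0$ the solutions of Lemma \ref{lem_bolt} are the metrics of \cite{HM98},
\[
h(r)=\cosh^{4/n}\!\big(\tfrac{\sqrt n}2r\big)\Big(\bar h_*+\tfrac4n\tanh^2\!\big(\tfrac{\sqrt n}2r\big)\,\omega_*\otimes\omega_*\Big).
\]
So $\Psi(0,\cdot)$ is defined on all of $\pca_Z$, and it maps $h_*$ to the unit volume multiple of $\bar h_*+\frac4n\omega_*\otimes\omega_*$. This is a diffeomorphism onto $\pca_1$. Scale $k$ so that it lies in $\pca_1$. By Proposition \ref{prop_proper} and homotopy invariance, the Brouwer degree of $\Psi(t,\cdot)$ at $k$ is defined and equals $\pm1$ for all $t\in[0,1]$. Thus $\Psi(1,h_*)=k$ for some $h_*$.

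The corresponding Einstein metric $g=dr^2+\phi^2\omega\otimes\omega+\bar h$ descends to $(0,\infty)\times Y$, the complement of the zero section in $Y\times_{S^1}\RR^2$. In a local trivialization with polar coordinates $(r,\vartheta)$ on the fibre, $\omega-d\vartheta$ and $\bar h$ are tensors on the base depending smoothly on $r^2$, and $\phi^2=r^2+r^4f(r^2)$ with $f$ smooth. Since $dr^2+r^2d\vartheta^2$ and $r^2d\vartheta$ are smooth on $\RR^2$, the metric $g$ extends smoothly over the zero section. By Lemma \ref{lem_AH} it is Poincar\'e--Einstein with conformal infinity $[k]$.
\end{proof}

\section{The cusp}\label{sec_cusp}

In this section we prove Theorem \ref{thm_D}. Let $h$ be a complete solution. By Proposition \ref{prop_apriori} the limits $\theta_\pm=\lim_{r\to\pm\infty}\theta$ exist and are positive. By \eqref{eq_bounds}, the trajectory $(\nu,\ell)$ of \eqref{eq_bracket} is bounded.

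\begin{lemma}\label{lem_limits}
Every accumulation point $(\nu_\infty,D)$ of $(\nu,\ell)$ as $r\to\pm\infty$ satisfies \eqref{eq_sol}, with $D$ a derivation of $\nu_\infty$ and $\tr D=\theta_\pm$. In particular $|L'|\to0$, $|L|\to1$, and $\theta\geq\sqrt\sigma$ on $\RR$.
\end{lemma}

\begin{proof}
The trajectory through $(\nu_\infty,D)$ describes a solution for the bracket $\nu_\infty$ with $\theta\equiv\theta_\pm$. Along it $\ep=0$ by \eqref{eq_theta}, and so $\eca=0$ by \eqref{eq_eps}. Thus $\ell'=0$ and $\ell$ is a derivation. The bound $\theta_-^2\geq\sigma$ follows from Corollary \ref{cor_strat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_D}]
In an orthonormal frame the curvature of $g$ is polynomial in $(\nu,\ell)$, hence bounded.

Suppose that $\mu\neq0$. Since $|L|\leq1$ and $|B|=\sqrt\sigma$, the $\beta$-volume is monotone:
\[
s_0\,(\log v_\beta)'=\theta-\la B,L\ra\geq\theta_--\sqrt\sigma\geq0 .
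\]
On the other hand, $v_\beta$ is bounded away from zero, by Theorem \ref{thm_BL}, (i) and $|\mu|_h^2\leq4s_0$. Letting $r\to-\infty$ we conclude that $\theta_-=\sqrt\sigma$. Every accumulation point $(\nu_\infty,D)$ at $-\infty$ therefore has $s(\nu_\infty)=s_0$, and $\nu_\infty\in\sca_\beta$ by Corollary \ref{cor_strat}. By Theorem \ref{thm_BL}, (iii) and \eqref{eq_sol}, the pair $(\nu_\infty,D)$ is determined by $\Ss$ up to the action of $\Or(\sg)$. If $\mu=0$ the same is true, since then $D=\Id/\sqrt n$.

Exponential coordinates are global on a simply-connected completely solvable group, and in them a left-invariant metric depends smoothly on the bracket and the inner product. So if $(\nu,\ell)(r_j)\to(\nu_\infty,D)$, then $(M,g,(r_j,e))$ converges smoothly to the metric $dr^2+\la e^{rD}\cdot,e^{rD}\cdot\ra$ on $\RR\times\Ss_\infty$, where $\Ss_\infty$ is the simply-connected group with bracket $\nu_\infty$. As $D$ is a derivation, this Einstein metric is left-invariant on a solvable group $\RR\ltimes\Ss_\infty$. Its isometry class depends neither on the sequence nor on $h$.
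\end{proof}

\section{The expanding end}\label{sec_end}

At $+\infty$ the limit may lie in another stratum, and it does depend on the solution. We show in this section that it is approached at an exponential rate.

\begin{lemma}\label{lem_exp}
A complete solution satisfies $|L'|\leq Ce^{-cr}$ for $r\geq0$.
\end{lemma}

\begin{proof}
The $\omega$-limit set of $(\nu,\ell)$ is connected. By Lemma \ref{lem_limits} and Corollary \ref{cor_strat}, the ordered eigenvalues of $L$ therefore converge to numbers $\lambda_1\leq\dots\leq\lambda_n$ with $\sum\lambda_i=\theta_+$ and $\sum\lambda_i^2=1$. For large $r$, let $\Lambda(r)$ be obtained from $L(r)$ by replacing each eigenvalue by its limit. Then $\Lambda$ is smooth, has constant spectrum and commutes with $L$. Hence $\nabla_r\Lambda$ is a commutator with $\Lambda$, and $\la\nabla_r\Lambda,L\ra=0$.

Apply \eqref{eq_weights} in an eigenbasis of $L$. For each $\alpha$, either $\alpha(\Lambda)=0$, or $\alpha(L)$ stays away from zero for large $r$. Thus
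\[
|\la\Ric,\Lambda\ra|\leq C\Hess s(L,L)\leq C\eca .
\]
The functions $\delta=\theta_+-\theta$ and $y=1-\la L,\Lambda\ra$ tend to zero, and they satisfy $\delta\geq0$ and $y\geq1-|L|\geq\ep/2\geq0$. Pairing \eqref{E1} with $\Lambda$ gives
\begin{equation}\label{eq_y}
\delta+\theta y=-y'-\la\Ric,\Lambda\ra\leq-y'+C\eca .
\end{equation}
Set $G=\ep'+\theta\ep+2\delta$. By Lemma \ref{lem_evol} we have $G'=-\eca-\ep^2$, and by Lemma \ref{lem_limits}, $G\to0$. So $G$ is non-increasing and $\int_r^\infty\eca\leq G(r)$. Integrating \eqref{eq_y} and the definition of $G$, we obtain
\[
\int_r^\infty(\delta+\theta y)\leq y(r)+CG(r),\qquad \int_r^\infty G\leq2\int_r^\infty(\delta+\theta y).
\]
Since $\theta\geq1$, the function $I(r)=\int_r^\infty(y+G)$ is finite and satisfies $I\leq-CI'$. Hence $I$ decays exponentially, and so does
\[
\int_{r+1}^\infty|L'|^2\leq G(r+1)\leq I(r).
\]
As $|L'|$ is Lipschitz by \eqref{eq_bracket}, the lemma follows.
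\end{proof}

We will use the following consequence of the convexity of the distance function of $\pca$. Let $h_0,h_1$ be curves with velocities $L_0,L_1$ and let $\rho=\dist(h_0,h_1)$. Denote by $J$ the velocity of the geodesic $[0,1]\to\pca$ from $h_0(r)$ to $h_1(r)$. Then, where $\rho>0$,
\begin{equation}\label{eq_dist}
\rho\rho'=\la L_1,J\ra-\la L_0,J\ra,\qquad \rho\rho''\geq\la L_1',J\ra-\la L_0',J\ra .
\end{equation}
Note also that an inequality $\rho''+a\rho'\geq-f$, with $a$ smooth and $f\geq0$ continuous, holds in the sense of distributions once it holds on $\{\rho>0\}$.

\begin{proposition}\label{prop_infinity}
A complete solution $h$ is asymptotic to exactly one soliton infinity. If $\gamma$ represents it, then $\dist(h(r),\gamma(r))\leq Ce^{-cr}$ for $r\geq0$, and $|L-\gamma'|\to0$ after parallel transport.
\end{proposition}

\begin{proof}
For $0\leq t<R$, compare $h$ with the geodesic which agrees with it at $t$ and at $R$. By \eqref{eq_dist} their distance satisfies $\rho''\geq-|L'|$, so on $[t,R]$
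\[
\rho\leq\int_t^\infty(r-t)\,|L'|\,dr\leq Ce^{-ct}.
\]
Letting $R\to\infty$ along a subsequence, we get a geodesic $\gamma_t$ with $\gamma_t(t)=h(t)$ and $\dist(h,\gamma_t)\leq Ce^{-ct}$ on $[t,\infty)$. By Lemma \ref{lem_geod} all $\gamma_t$ define the same filtration, and $[\gamma_t]$ converges exponentially as $t\to\infty$. Let $\gamma(r)=k(e^{rD}\cdot,e^{rD}\cdot)$ be any geodesic with this filtration and with $[\gamma]=\lim[\gamma_t]$. The same lemma shows that $\dist(h,\gamma)\to0$. Applying it once more to $\gamma$ and $\gamma_t$, with $r_0=t$ and $r=2t$, gives the exponential rate. Since $|L'|\to0$, the velocities converge as well.

Now $|e^{rD}\cdot\mu|_k=|\mu|_{\gamma(r)}$ is bounded, because $|\mu|_{h(r)}$ is. So the filtration is compatible with the bracket. Pull back \eqref{E1} by $e^{-rD}$ and let $r\to\infty$. The inner product, the bracket, $L$ and $L'$ converge to $k$, $\mu_{\gr}$, $D$ and $0$, and we obtain \eqref{eq_sol} with $\tr D=\theta_+$. Uniqueness follows from Lemma \ref{lem_geod}.
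\end{proof}

\section{Proof of Theorem \ref{thm_B}}\label{sec_B}

It remains to show that each soliton infinity belongs to exactly one complete solution. Both existence and uniqueness rest on a monotonicity formula for pairs of solutions.

Using Corollary \ref{cor_strat}, fix $s_1$ with $s_0<s_1<n-1$. We call a solution \emph{tame} if $s\leq s_1$ and $\theta$ is positive and bounded. By \eqref{E2} we then have $|L|<\theta$ and $\theta\geq c_1:=\sqrt{n-1-s_1}$. So a tame solution can be parametrized by $x=\log v$. Denoting $x$-derivatives by a dot, its velocity is $\dot h=L/\theta$, and
\begin{equation}\label{eq_lapse}
\theta^2=\frac{n-1-s}{1-|\dot h|^2}.
\end{equation}
Complete solutions are tame by Proposition \ref{prop_apriori}.

\begin{lemma}\label{lem_mono}
Let $h_0,h_1$ be tame solutions parametrized by $x$. Let $h_t(x)$, $t\in[0,1]$, be the geodesic from $h_0(x)$ to $h_1(x)$, with velocity $J$ and length $d(x)$. Then
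\[
m(x)=e^x\big(\la L_1,J\ra_{t=1}-\la L_0,J\ra_{t=0}\big)
\]
satisfies $\dot m\geq c_1e^x\dot d^{\,2}$ almost everywhere.
\end{lemma}

\begin{proof}
The level sets of $x$ are totally geodesic, so $\tr J=0$. Consider $f_1=n-1-s(h_t)$ and $f_2=1-|\dot h_t|^2$. By convexity of $s$ and non-positivity of the curvature,
\[
\partial_t^2f_1\leq0,\qquad \partial_t^2f_2\leq-2|\nabla_xJ|^2\leq-2\dot d^{\,2}.
\]
In particular $f_1\geq c_1^2$ and $0<f_2\leq1$ for all $t$. The geometric mean is concave and increasing in both variables. Hence $F=e^x\sqrt{f_1f_2}$ satisfies
\[
\partial_t^2F\leq\tfrac12e^x\sqrt{f_1/f_2}\;\partial_t^2f_2\leq-c_1e^x\dot d^{\,2}.
\]
At $t=0$ and $t=1$ we have $\sqrt{f_1/f_2}=\theta$ and $\nabla_x(e^xL)=\theta^{-1}e^x(\Ric+\Id)$, so there
\[
\partial_tF=-e^x\big(\theta^{-1}\la\Ric,J\ra+\la L,\nabla_xJ\ra\big)=-\partial_x\big(e^x\la L,J\ra\big).
\]
Thus $\dot m=-\int_0^1\partial_t^2F\,dt$, and the claim follows.
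\end{proof}

\begin{proposition}\label{prop_uniq}
Two complete solutions with the same soliton infinity coincide.
\end{proposition}

\begin{proof}
We first show that $\rho(r)=\dist(h_0(r),h_1(r))$ is $O(e^{-\theta_+r})$. By Proposition \ref{prop_infinity} it decays at some exponential rate. In the notation of \eqref{eq_dist}, let
\[
j_i=\la L_i,J\ra,\qquad j=j_0+j_1,\qquad \bar\theta=\tfrac12(\theta_0+\theta_1),\qquad E=\theta_1-\theta_0+j .
\]
We have $j_1=\partial_2\Phi(L_1)$ and $j_0=-\partial_1\Phi(L_0)$, where $\Phi=\frac12\dist^2$. In $j'$ the mixed second derivatives of $\Phi$ cancel, and Hessian comparison gives
\[
j'=|L_1|^2-|L_0|^2+O(\rho^2)+\la L_0',J\ra+\la L_1',J\ra .
\]
By \eqref{eq_theta} and Lemma \ref{lem_exp} we get $|E'|\leq Ce^{-cr}\rho$. Also $E\to0$.

Since $\Ric+\Id$ is the gradient of the convex function $\frac12s+x$, equations \eqref{eq_dist} and \eqref{E1} imply
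\[
\rho\rho''\geq\theta_0j_0-\theta_1j_1=-\bar\theta\rho\rho'-\tfrac12(E-j)\,j\geq-\bar\theta\rho\rho'-|E|\,\rho ,
\]
where we used $|j|\leq2\rho$. That is, $(\bar v\rho')'\geq-\bar v|E|$, where $\bar v=\sqrt{v_0v_1}$ is comparable to $e^{\theta_+r}$ for $r\geq0$. If $\rho=O(e^{-\lambda r})$ with $\lambda>0$, then $E=O(e^{-(\lambda+c)r})$. Integrating first from $0$ to $r$ and then from $r$ to $\infty$, we obtain
\[
\rho\leq C\big(e^{-\theta_+r}+e^{-(\lambda+c/2)r}\big).
\]
After finitely many such steps, $\rho=O(e^{-\theta_+r})$.

Now parametrize both solutions by $x$. Since $x$ is a Lipschitz function on $\pca$ and $|\dot h_i|\leq1$, the above estimate gives $d(x)=O(e^{-x})$ as $x\to+\infty$. After parallel transport $|m|\leq e^xd\,|L_1-L_0|$, so $m\to0$ as $x\to+\infty$ by Proposition \ref{prop_infinity}. As $x\to-\infty$, $d$ grows at most linearly, and again $m\to0$. By Lemma \ref{lem_mono}, $d$ is constant, hence zero. By \eqref{eq_lapse} the two parameters $r$ differ by a constant, which vanishes because $\rho\to0$.
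\end{proof}

We turn to existence, beginning with cusps with a prescribed boundary.

\begin{lemma}\label{lem_dirichlet}
There exists $\Theta>0$ such that for every $h_*\in\pca$ with $s(h_*)\leq s_1$ there is a tame solution on $(-\infty,0]$ with $h(0)=h_*$ and $\theta\leq\Theta$.
\end{lemma}

\begin{proof}
For small $\kappa>0$ consider the vector field $\xi_0=(B-\kappa\Id)/(\sigma-n\kappa)$ on $\pca$. By Corollary \ref{cor_strat} it has trace one and constant norm less than one, and $ds(\xi_0)>0$ wherever $s>0$. Choose $\Theta>\sqrt n$ with $|\xi_0|^2<1-(n-1)/\Theta^2$.

Let $W$ be the closed set of pairs $(h,L)$ satisfying \eqref{E2}, $s\leq s_1$ and $0<\theta\leq\Theta$. In terms of $\xi=L/\theta$, its fibre over $h$ is the ball
\[
W_h=\big\{\xi:\ \tr\xi=1,\ |\xi|^2\leq1-(n-1-s)/\Theta^2\big\}.
\]
The boundary of this ball is $\{\theta=\Theta\}$, and $\xi_0(h)$ is an interior point.

We follow solutions backwards in $r$; they exist as long as they stay in $W$. The points which leave $W$ immediately are exactly those of
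\[
W^-=W\cap\big(\{\theta=\Theta\}\cup\{s=s_1,\ s'\leq0\}\big).
\]
Indeed, $\theta'<0$ where $\theta=\Theta$ by \eqref{eq_theta}, and $s''>0$ where $s=s_1$, $s'=0$ by \eqref{eq_s}. Since $W$ and $W^-$ are closed, Wa\.zewski's lemma \cite[Ch.~II]{Con78} shows that the exit point in $W^-$ depends continuously on the initial point, on the set of those which do exit.

Suppose that all points of $W_{h_*}$ exit. By the choice of $\xi_0$, the trace-free vector $\xi-\xi_0(h)$ has no zeros on $W^-$. Evaluate it at the exit point and transport it to $h_*$ along the connecting geodesic. This gives a continuous vector field without zeros on the ball $W_{h_*}$, equal to $\xi-\xi_0(h_*)$ on the boundary, which contradicts Brouwer's theorem.
\end{proof}

\begin{lemma}\label{lem_local}
For every soliton infinity there is a tame solution on some half-line $[r_0,\infty)$ which is asymptotic to it.
\end{lemma}

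\begin{proof}
Consider the modified equation
\[
L'+\theta L=\Ric+\Id+\tfrac{1}{n-1}\,\cca\,\Id ,
\]
along which $\cca'=0$. Write $h(r)=p(r)(e^{rD}\cdot,e^{rD}\cdot)$ and $y=(p-k,p')$. The equation becomes $y'=f(e^{rD}\cdot\mu,y)$ with $f$ smooth, and $f(\mu_{\gr},0)=0$ by \eqref{eq_sol} and Corollary \ref{cor_strat}. So near $y=0$ it has the form $y'=Ay+R(r,y)$, with $A$ constant and
\[
|R(r,0)|\leq Ce^{-cr},\qquad |\partial_yR|\leq C(e^{-cr}+|y|).
\]
Choose $\lambda\in(0,c)$ such that no eigenvalue of $A$ has real part $-\lambda$. By variation of constants, $\partial_r-A$ has a right inverse which is bounded for the norm $\sup_{r\geq r_0}e^{\lambda r}|y|$, uniformly in $r_0$. For large $r_0$, the contraction principle yields a solution $y=O(e^{-\lambda r})$.

Along it, $\theta\to\tr D>0$, $|L|\to1$ and $s\to n-(\tr D)^2\leq s_0$, by Corollary \ref{cor_strat}. Hence $\cca\equiv0$, so that \eqref{E1} and \eqref{E2} hold. After increasing $r_0$, the solution is tame.
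\end{proof}

\begin{proposition}\label{prop_exist}
Every soliton infinity arises from a complete solution.
\end{proposition}

\begin{proof}
Let $\tilde h(x)$, $x\geq x_0$, be the solution from Lemma \ref{lem_local}. For $x_1>x_0$, Lemma \ref{lem_dirichlet} gives a tame solution $h_{x_1}(x)$, $x\leq x_1$, with $\theta\leq\Theta$ and $h_{x_1}(x_1)=\tilde h(x_1)$. We apply Lemma \ref{lem_mono} to these two on $[x_0,x_1]$, and set $I=\int_{x_0}^{x_1}e^x\dot d^{\,2}\,dx$. Since $d(x_1)=m(x_1)=0$, we get
\[
c_1I\leq-m(x_0)\leq C\,d(x_0),\qquad d(x)^2\leq e^{-x}I,
\]
the latter by Cauchy--Schwarz. Here $C$ does not depend on $x_1$. It follows that $I\leq C$ and $d(x)\leq Ce^{-x/2}$ on $[x_0,x_1]$. In particular the initial values of $h_{x_1}$ at $x_0$ stay in a compact set. Along a sequence $x_1\to\infty$ we obtain a tame solution $h$, defined for all $x$ and hence for all $r$, with $\dist(h(x),\tilde h(x))\to0$ as $x\to\infty$.

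To verify \eqref{E3}, let $0\neq X\in\sg$. By \eqref{eq_bounds} we have $|\tr(L\ad X)|\leq C|X|_h$, and by \eqref{E2},
\[
\big(\log(v|X|_h)\big)'\geq\theta-|L|\geq c_1^2/(2\Theta).
\]
So the constant $v\tr(L\ad X)$ tends to zero as $r\to-\infty$, and $h$ is complete.

By Proposition \ref{prop_infinity}, $h$ is asymptotic to a unit speed geodesic. When parametrized by $x$, its distance to the geodesic representing the given infinity tends to zero. So $x$ grows at the same rate along both, and after a translation in $r$ the solution $h$ is asymptotic to the given infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Since $\Ss$ has no non-trivial compact subgroups, it acts freely, and $M/\Ss$ is a line or a circle. A geodesic normal to the orbits gives an equivariant covering $\RR\times\Ss\to M$, on which the metric is described by a complete solution. If $M/\Ss$ were a circle, $h$ would be periodic up to inner automorphisms. Then $v$ would be periodic by unimodularity, contradicting Proposition \ref{prop_apriori}. Thus $M=\RR\times\Ss$, and we may assume $\theta>0$. The theorem now follows from Propositions \ref{prop_infinity}, \ref{prop_uniq} and \ref{prop_exist}.
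\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_C} and \ref{cor_E}]
Consider the soliton infinities with $D=\Id/\sqrt n$. By Proposition \ref{prop_infinity} and Lemma \ref{lem_AH}, the corresponding complete solutions have conformal infinity $[k]$, and translating $r$ rescales $k$. For any other $D$ the conformal class of $h(r)$ diverges. This proves Corollary \ref{cor_C}.

An infranilmanifold is a quotient $Y=\Gamma\backslash\N$ with $\Gamma\subset\N\rtimes F$, where $F$ is a finite group of automorphisms. Choose $k$ to be $F$-invariant. By Proposition \ref{prop_uniq} all $h(r)$ are $F$-invariant, so $g$ descends to $\RR\times Y$. Its curvature is bounded by Theorem \ref{thm_D}, and the end $r\to-\infty$ has finite volume because $\theta\geq\sqrt\sigma$.
\end{proof}

\begin{remark}\label{rem_heis}
Let $\Ss$ be the three-dimensional Heisenberg group. Then $\gr\sg$ is either isomorphic to $\sg$ or abelian. In the first case $\theta_+=\theta_-$, so $\eca\equiv0$ and $M$ is the complex hyperbolic plane. In the second case, all soliton infinities agree up to automorphisms and scaling. Hence there are exactly two complete metrics up to isometry. They are the two found in \cite{CS22}, so the additional symmetry assumed there is automatic.
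\end{remark}

\end{document}
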